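\documentclass[11pt]{amsart}

\usepackage[french,english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Ham}{\mathrm{Ham}_c}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hW}{\widehat W}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
\newtheorem*{question*}{Question}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\title[A reduction which is not symplectic]{A symplectic homeomorphism whose reduction is not symplectic}
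\author{Claude}
\date{Autonomous unpublished manuscript}

\selectlanguage{english}
\begin{abstract}
Humili\`ere, Leclercq and Seyfaddini asked whether the coisotropic reduction of a symplectic homeomorphism is again a symplectic homeomorphism.

We show that this can fail even when the ambient map is a product $\psi\times\id$ near the coisotropic submanifold and $\psi$ is a symplectic diffeomorphism outside a circle. Such examples exist over every closed symplectic manifold of large dimension with non-zero first Betti number. On the torus, $\psi$ preserves the volume, the Gromov width, and every inner capacity of simply connected open sets. It is locally a uniform limit of symplectic embeddings, so the local and global definitions of a symplectic homeomorphism are not equivalent.

The proof concentrates the Calabi invariant at a point, at small cost in Hofer's norm, and then dissolves it after stabilization by a two-torus.

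\bigskip
\selectlanguage{french}
\noindent\textsc{Résumé.} Nous construisons, en grande dimension, un homéomorphisme symplectique égal à un produit $\psi\times\id$ au voisinage d'une hypersurface, et dont la réduction $\psi$ n'est pas un homéomorphisme symplectique. L'application $\psi$ est pourtant lisse et symplectique hors d'un cercle, et elle est localement limite uniforme de plongements symplectiques.
\end{abstract}

\selectlanguage{english}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Context and main result}

A homeomorphism of a closed symplectic manifold is called \emph{symplectic} if it is a uniform limit of symplectic diffeomorphisms. By the Gromov--Eliashberg theorem, this agrees with the usual notion for smooth maps. One may also localize the definition, as in \cite[Section 2.1]{HLS15}. We call a homeomorphism \emph{locally symplectic} if, near each point, it and its inverse are uniform limits of symplectic embeddings.

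Symplectic homeomorphisms can be very flexible along symplectic submanifolds \cite{BO16}. Along coisotropic submanifolds they obey the following rigidity theorem of Humili\`ere, Leclercq and Seyfaddini.

\begin{theo}[\cite{HLS15}]
Suppose that a symplectic homeomorphism $\phi$ sends a coisotropic submanifold $C$ onto a smooth submanifold $C'$. Then $C'$ is coisotropic, and $\phi$ sends characteristic leaves to characteristic leaves.
\end{theo}

Thus $\phi$ induces a homeomorphism $\phi_R$ between the spaces of leaves. When these are manifolds they are symplectic, and the same authors raised the following problem.

\begin{question*}[\cite{HLS16}]
Is the reduction $\phi_R$ a symplectic homeomorphism?
\end{question*}

The answer is yes when $\phi_R$ is smooth \cite{BO16,HLS16}. Opshtein proposed the weaker problem of deciding whether $\phi_R$ preserves capacities. Buhovsky and Opshtein \cite{BO16} proved a non-squeezing property when $C$ is a hypersurface, and further non-squeezing theorems for reductions are due to Bustillo \cite{Bus} and Opshtein \cite{Ops}. The main theorem of \cite{HLS16} states that $\phi_R$ preserves the spectral invariant $c_+$, and hence the spectral capacity, when $C$ is a standard subtorus of a torus.

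We show that the answer to the question is negative even in the most favorable situation, and for a reason which has nothing to do with capacities or volume. Denote by $(q,p)$ the coordinates on $\T^2=(\R/\Z)^2$.

\begin{theo}\label{theo:main}
There exists an integer $n_0$ with the following property. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n+2$, with $n\geq n_0$ and $H^1(M;\R)\neq0$. Then there are a symplectic homeomorphism $\phi$ of $M\times\T^2$ and a homeomorphism $\psi$ of $M$ such that:
\begin{enumerate}
\item $\phi=\psi\times\id$ on $M\times\{|p|\leq 1/8\}$;
\item $\psi$ is locally symplectic, and it is a symplectic diffeomorphism of the complement of an embedded circle;
\item $\psi$ is not a symplectic homeomorphism.
\end{enumerate}
\end{theo}

By (1), $\phi$ preserves the hypersurface $\{p=0\}$ and its reduction is $\psi$. Items (2) and (3) show that the local and global definitions of a symplectic homeomorphism differ on each of these manifolds.

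In the setting of \cite{HLS16} we can say more. Let $c$ be any function on open sets which is monotone under symplectic embeddings, for example any capacity. Its inner regularization is $\check c(U)=\sup\{c(U')\,|\,U'\Subset U\}$.

\begin{corol}\label{corol:tori}
Let $k_1>n_0$ and $k_2\geq1$. There is a symplectic homeomorphism of $\T^{2(k_1+k_2)}$ preserving $C=\T^{2k_1+k_2}\times\{0\}^{k_2}$ whose reduction $\phi_R$ is not a symplectic homeomorphism of $\T^{2k_1}$, although:
\begin{itemize}
\item $\phi_R$ preserves the volume and the Gromov width of every open set;
\item $\check c(\phi_R(U))=\check c(U)$ for every $c$ as above and every simply connected open set $U$.
\end{itemize}
\end{corol}

By \cite{HLS16}, this map also preserves the spectral capacity. The usual proof of the Gromov--Eliashberg theorem rests on the fact that uniform limits of symplectomorphisms preserve capacities. The corollary shows that, on a torus, preserving all of the above quantities does not characterize these limits.

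The integer $n_0$ is not explicit, because it depends on the number of commutators supplied by one application of Banyaga's perfectness theorem. Our obstruction lives in $H_1(M;\R)$, so the method gives no counterexample on simply connected manifolds. It also says nothing in low dimensions.

\subsection{Main tools: concentration of the Calabi invariant}\label{sec:tools}

Let $B(r)\subset\C^n$ be the open ball of capacity $r$, let $Q(\ell)=(-\ell,\ell)^{2n}$, and let $\phi_H$ be the time--1 map of a Hamiltonian $H$. Our first tool is the following statement. It is the only place where the dimension must be large.

\begin{theo}\label{theo:concentration}
There exists $n_0$ such that the following holds for all $n\geq n_0$. There are smooth functions $G_j$ on $\C^n$ and a geometric sequence $\rho_j\to0$ such that:
\begin{enumerate}
\item $G_j$ is supported in $Q(2^{-j})\subset B(\rho_j)$, $0\leq G_j\leq 4^{nj}$, and $\int G_j\to 9^{-n}$;
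\item for each $j$ there is a smooth family of Hamiltonians $H_j^v$, $v\in[-1,1]$, supported in $B(\rho_j)$, with
\[
\phi_{H_j^v}\,\phi_{vG_j}=\phi_{vG_{j+1}}
\qquad\text{and}\qquad
\int_0^1\max_{v,z}|H_j^v(t,z)|\,dt\leq\rho_j .
\]
\end{enumerate}
\end{theo}

The sequence $\phi_{G_j}$ is therefore Cauchy for Hofer's metric and converges uniformly to the identity, while its Calabi invariant stays away from zero. Joining its terms gives a continuous Hamiltonian $H$, in the sense of Oh and M\"uller \cite{OM}, which generates a loop $\psi_t$ and has non-zero integral. On the disc this is impossible, by the Weyl law of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS}. See \cite{MSS} for a discussion of Weyl laws in higher dimensions.

\subsubsection*{Main steps of the construction}\ 

\medskip
\noindent\textbf{1. Absorption:} We consider hypersurface pieces of the form (graph) $\times$ (polydisc), which we call walls. Any neighborhood of a wall of genus two contains many disjoint Hamiltonian images of a rescaled copy of itself. In large dimension their number exceeds the inverse of the ratio of volumes. The gain comes from using the same two handles in $\lfloor (n-1)/2\rfloor$ commuting factors at once. Iterating this gives Theorem \ref{theo:concentration}.

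\medskip
\noindent\textbf{2. Dissolution:} We interpolate between $\phi_{G_j}\times\id$, near $\{p=0\}$, and a map of $\C^n\times\T^2$ which is joined to the identity by a path that is small both uniformly and in Hofer's norm. Consequently $\psi_t\times\id$ extends from a neighborhood of $\{p=0\}$ to a limit of \emph{smooth} Hamiltonian loops.

\medskip
\noindent\textbf{3. Mass flow against flux:} The map $\psi$ is the suspension of the loop $\psi_t$, placed around a homologically essential circle. Its mass flow in the sense of Fathi \cite{Fat} is $\int H\neq0$. On the other hand, symplectomorphisms close to $\psi$ have small flux, and for them the flux determines the mass flow.

\begin{remark}
Several ideas are borrowed. The averaging of Section \ref{sec:averaging} is a form of Sikorav's trick \cite{Sik90,HZ}, and our commutator identities come from \cite{EP,BIP}. Thin surfaces of positive genus were introduced into embedding problems by Guth \cite{Gut}. The lifts of Section \ref{sec:graph} are those of symplectic folding \cite{LM,Gut}. The relation between commutators and Hamiltonian fibrations over surfaces was used by Entov \cite{Ent}, and Edtmair \cite{Edt} related it to packings. Closest to Step 1 is \cite{OAI}, where a handle and Moser's argument turn a pointwise inequality between Hamiltonians into a ball packing. What we add in that step is the sharing of handles between factors and the iteration which this permits.
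\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects conventions and elementary facts on Hofer's norm. Theorem \ref{theo:concentration} is proved in Section \ref{sec:walls}. In Section \ref{sec:stab} we construct the loops on $\C^n\times\T^2$. Theorem \ref{theo:main} and Corollary \ref{corol:tori} are proved in Section \ref{sec:proof}.

\section{Hofer's norm and commutators}\label{sec:prelim}

\subsection{Conventions}

We write $B(r)=B^{2n}(r)=\{\pi|z|^2<r\}$, $D(r)=B^2(r)$, and $\mu_r(z)=\sqrt r\,z$. Unless stated otherwise, Hamiltonians are smooth, compactly supported and defined for $t\in[0,1]$. Our sign convention is $\omega(X_H,\cdot)=-dH$, and $\phi_H=\phi_H^1$. Recall that
\begin{equation}\label{eq:formulas}
\begin{split}
(\phi_F^t)^{-1}\phi_G^t\ &\text{ is generated by }(G_t-F_t)\circ\phi_F^t,\\
\mu_r\phi_H^t\mu_r^{-1}\ &\text{ is generated by }rH\circ\mu_r^{-1}.
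\end{split}
\end{equation}
On $\C^n$, the Calabi invariant $\int_0^1\int H_t\,dz\,dt$ depends only on $\phi_H$ and is a homomorphism. Banyaga \cite{Ban} proved that every element of its kernel in $\Ham(B(r))$ is a product of commutators $[a,b]=aba^{-1}b^{-1}$ of elements of $\Ham(B(r))$.

We need Hofer's norm with a parameter and with control of supports. Let $\mathcal G(r)$ be the group of families $g=(\phi_{H^v})_{v\in[-1,1]}$, where $H^v$ is a smooth family of Hamiltonians supported in a compact subset of $B(r)$. It contains $\Ham(B(r))$ as the constant families. Set
\[
\|g\|_r=\inf\int_0^1\max_{v,z}|H^v_t(z)|\,dt,
\]
where the infimum is over all such families generating $g$. This quantity is symmetric, subadditive and non-increasing in $r$. It is invariant under conjugation by $\mathcal G(r)$ and by unitary maps, and $\|\mu_a g\mu_a^{-1}\|_{ar}=a\|g\|_r$.

\subsection{Two facts on commutators}

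\begin{lemma}[\cite{EP}]\label{lem:comm}
There is a constant $C_0\geq1$, depending only on $n$, such that $\|[a,b]\|_{C_0r}\leq C_0r$ for all $a,b\in\mathcal G(r)$.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. Fix $f\in\Ham(\C^n)$ displacing $B(1)$. Since $fa^{-1}f^{-1}$ commutes with $b$, we have $[a,b]=[[a,f],b]$. Its norm is at most four times that of $f$.
\end{proof}

\begin{lemma}[\cite{BIP}]\label{lem:BIP}
Given $r$ and $N$, there is $r'$ such that every product of $N$ commutators in $\Ham(B(r))$ is a product of two commutators in $\Ham(B(r'))$.
\end{lemma}

\begin{proof}
Choose $r'$ and $f\in\Ham(B(r'))$ so that the sets $f^i(B(r))$, $0\leq i\leq N$, are disjoint, and write $a^{(i)}=f^iaf^{-i}$. Let $x=c_1\cdots c_N$ be a product of commutators. Put $x_i=c_{i+1}\cdots c_N$ and $w=\prod_{i=0}^{N-1}x_i^{(i)}$. Then $x=[w,f]\prod_{i=1}^Nc_i^{(i)}$. The last product is a single commutator, since the subgroups $\Ham(f^i(B(r)))$ commute with each other.
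\end{proof}

\subsection{Averaging}\label{sec:averaging}

Let $H$ be supported in a compact set $A$, and let $g_1,\dots,g_N$ be symplectomorphisms such that the sets $g_k(A)$ are pairwise disjoint. Cut the isotopy of $H$ into $N$ pieces, with Hamiltonians $H^k_t=\frac1NH_{(k-1+t)/N}$ and time--1 maps $a_k$. The \emph{average} of $H$ over the $g_k$ is
\[
H'=\sum_{k=1}^NH^k\circ g_k^{-1}.
\]
It is supported in $\bigcup g_k(A)$ and satisfies
\begin{equation}\label{eq:average}
\max|H'|\leq\frac{\max|H|}{N},\qquad \phi_H=a_N\cdots a_1,\qquad \phi_{H'}=\prod_kg_ka_kg_k^{-1}.
\end{equation}
Suppose that $A\subset B(r)$ and $g_k\in\Ham(B(r))$. Then $\phi_{H'}\phi_H^{-1}$ is a product of $N$ commutators, also when $H$ depends on the parameter $v$. By Lemma \ref{lem:comm},
\begin{equation}\label{eq:avcost}
\|\phi_{H'}\phi_H^{-1}\|_{C_0r}\leq NC_0r .
\end{equation}

We will also need a version with $C^0$ control, on $\C^n\times\T^2$ with its flat metric. By a \emph{path} we mean a family $\phi_K^sg$, $s\in[0,1]$. Its \emph{length} is $\int_0^1\max|K_s|\,ds$, its \emph{size} is $\max_sd_{C^0}(\phi_K^sg,\id)$, and its \emph{support} is that of $K$. Denote by $\Delta(H)$ the supremum of the diameters of the trajectories $\{\phi_H^t(x)\}_{t\in[0,1]}$.

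\begin{lemma}\label{lem:C0average}
Suppose that each $g_k$ is the endpoint of an isotopy $g_k^s$, generated by a Hamiltonian $P_k$ which need not be compactly supported. Suppose also that these isotopies move each point of $A$ by at most $\eps$. Then $\Delta(H')\leq\Delta(H)+2\eps$, and there is a path from $\phi_H$ to $\phi_{H'}$, supported in $\bigcup_{k,s}g_k^s(A)$, with
\[
\text{size}\leq3\Delta(H)+4\eps,\qquad \text{length}\leq\sum_k\int_0^1\osc_{g_k^s(A)}P_{k,s}\,ds .
\]
\end{lemma}

\begin{proof}
The non-constant trajectories of $H'$ are images under the $g_k$ of pieces of trajectories of $H$. This gives the first assertion. For the second, concatenate for $k=1,\dots,N$ the paths
\[
s\longmapsto(a_N\cdots a_{k+1})\cdot c_s\cdot\prod_{i<k}g_ia_ig_i^{-1},\qquad c_s=g_k^sa_k(g_k^s)^{-1}.
\]
The first factor is within $\Delta(H)$ of the identity. The other two are within $\Delta(H)+2\eps$, the last one because its terms have disjoint supports. The path $c_s$ is generated by $P_{k,s}-P_{k,s}\circ c_s^{-1}$. This function is supported in $g_k^s(A)$ and is bounded by the oscillation of $P_{k,s}$ on that set. Multiplying on the left by $a_N\cdots a_{k+1}$ composes it with a map supported in $A$.
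\end{proof}

\section{Walls and concentration of the Calabi invariant}\label{sec:walls}

\subsection{Walls}

\begin{definition}
A \emph{wall} is a set $W=\iota(\Theta\times\overline{D(1)})\subset\C^2$, where $\Theta$ is a finite connected graph, with smooth edges, in a symplectic surface $S$, and $\iota\colon S\times D(2)\to\C^2$ is a symplectic embedding. For $n\geq3$ we write
\[
\hW=W\times\overline{D(1)}^{\,n-2}\subset\C^n .
\]
\end{definition}

The point of the next proposition is that $\rho$ does not depend on $\delta$.

\begin{prop}\label{prop:spike}
For each wall $W$ there exists $\rho>0$ such that, for every $\delta>0$, there is a Hamiltonian $K$ supported in $B^4(\rho)$ with the following properties:
\begin{enumerate}
\item $K\geq-\delta$;
\item $K_t=2$ for all $t$ on a fixed neighborhood of $W$;
\item $\phi_K$ is a product of two commutators in $\Ham(B^4(\rho))$.
\end{enumerate}
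\end{prop}

\begin{proof}
Let $S_0\subset S$ be a compact regular neighborhood of $\Theta$ with smooth boundary. Each boundary circle has an exterior collar $[0,2\eps)\times\R/\Z\Subset S$ with area form $dr\wedge dt$. Fix a smooth non-increasing function $\zeta$, equal to $2$ on $(-\infty,0]$ and to $0$ on $[\eps,\infty)$. Let $G$ be equal to $2$ on $S_0$, to $\zeta(r)$ on the collars, and to $0$ elsewhere.

The set $S_0\setminus\Theta$ is a union of annuli $A_l$, with areas $a_l$. Cut the union of $A_l$ and its collar along an arc which starts on $\Theta$ and equals $\{t=0\}$ in the collar. For $0<\tau\leq2\eps$, the union of $A_l$ and $\{r<\tau\}$ becomes an open disc $O_l(\tau)$ of area $a_l+\tau$, disjoint from $\Theta$. Fix area-preserving embeddings $e_l\colon\overline{D(a_l+\eps)}\to O_l(2\eps)$. Define $G'$ by
\[
G'(e_l(z))=\zeta(\pi|z|^2-a_l),
\]
and $G'=0$ elsewhere. Then $\int G'=\int G$. The functions $G$ and $G'$ do not depend on $\delta$.

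Given $\delta$, choose an integer $I$ such that $\eta=\eps/I$ satisfies $2\eta\max|\zeta'|\leq\delta$. Choose inductively strictly nested closed discs $\Delta_{l,i}\subset O_l((i+1)\eta)$ of area $a_l+i\eta$, for $0\leq i\leq I$. By Moser's argument there is $g\in\Ham(\bigcup_lO_l(2\eps))$ sending $e_l(\overline{D(a_l+i\eta)})$ onto $\Delta_{l,i}$ for all $l$ and $i$. Put $G''=G'\circ g^{-1}$ and $\Delta_{l,-1}=\emptyset$. On $\Delta_{l,i}\setminus\Delta_{l,i-1}$ we have $G''\leq\zeta((i-1)\eta)$ and $G\geq\zeta((i+1)\eta)$. Outside the discs $\Delta_{l,I}$ we have $G''=0$. Hence
\[
G-G''\geq-\delta,\qquad\text{and $G''$ vanishes near $\Theta$.}
\]

Fix $\chi\in C_c^\infty(D(2),[0,1])$ equal to $1$ near $\overline{D(1)}$. Use $\iota$ to view $F=G\chi$, $F'=G'\chi$ and $F''=G''\chi$ as functions on $\C^2$. Multiply a Hamiltonian generating $g$ by a fixed cut-off function on $D(2)$ equal to $1$ near $\supp\chi$. This gives $\tilde g$ with $F''=F'\circ\tilde g^{-1}$. All these objects are supported in a ball $B^4(r)$ independent of $\delta$.

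Set $K_t=(F-F'')\circ\phi_{F''}^t$. Property (1) is clear. Property (2) holds because $F=2$ and $F''=0$ near $W$. By \eqref{eq:formulas},
\[
\phi_K=\phi_{F''}^{-1}\phi_F=[\tilde g,\phi_{F'}^{-1}]\cdot(\phi_{F'}^{-1}\phi_F).
\]
The last factor is independent of $\delta$ and has zero Calabi invariant. By Banyaga's theorem, $\phi_K$ is thus a product of a number of commutators in $\Ham(B^4(r))$ which does not depend on $\delta$. Lemma \ref{lem:BIP} gives (3).
\end{proof}

\subsection{Flat connections}

Let $\Sigma$ be a surface with an area form $\sigma$, and let $Z\subset\C^d$ be open. A \emph{connection} is a 1--form $\alpha$ on $\Sigma\times Z$ which vanishes on vectors tangent to $Z$. In local coordinates on $\Sigma$, write $\alpha=-A\,dx-A'\,dy$. The lifts of $\partial_x$ and $\partial_y$ which are orthogonal to $Z$ for $\omega_Z+d\alpha$ are $\partial_x+X_A$ and $\partial_y+X_{A'}$. Evaluating $\omega_Z+d\alpha$ on them gives the \emph{curvature}
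\[
R_\alpha=\big(\partial_yA-\partial_xA'-\omega_Z(X_A,X_{A'})\big)\,dx\wedge dy .
\]
In particular, $\sigma+\omega_Z+d\alpha$ is symplectic as soon as $\sigma+R_\alpha>0$.

Call $\alpha$ \emph{flat} if $R_\alpha=0$. A smooth map $\Gamma$ from an open subset of $\Sigma$ to $\Ham(Z)$ defines a flat connection: take for $A$ and $A'$ the compactly supported Hamiltonians of $\partial_x\Gamma\circ\Gamma^{-1}$ and $\partial_y\Gamma\circ\Gamma^{-1}$ \cite{Ban}. This connection is unchanged if $\Gamma$ is multiplied on the right by a constant. By parallel transport, every flat connection with compact support in $Z$ arises locally in this way.

\begin{lemma}\label{lem:flat}
Let $Z=B^4(\rho)$, and let $K\geq-\delta$ be a Hamiltonian on $Z$ such that $\phi_K$ is a product of two commutators in $\Ham(Z)$.
\begin{enumerate}
\item There are smooth families $K^s$ and $a_i^s,b_i^s\in\Ham(Z)$, $s\in[0,1]$, trivial for $s=0$, such that $K^1=K$, $K^s\geq-\delta$, and $\phi_{K^s}=[a_1^s,b_1^s][a_2^s,b_2^s]$.
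\item Let $\Sigma_0$ be a compact surface of genus two with one boundary circle, with a collar coordinate $t\in\R/\Z$ along that circle. Let $K^s$ be as in (1), reparametrized so that it vanishes for $t$ near $0$ and $1$. Then there is a smooth family of flat connections $\alpha^s$ on $\Sigma_0\times Z$, with compact support in $Z$, such that $\alpha^0=0$ and $\alpha^s=-K^s\,dt$ near $\partial\Sigma_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Join the identity to the four entries of the commutators by arbitrary smooth paths. The group $\Ham(\C^2)$ is contractible \cite{Gro}, so the product of commutators of these paths is homotopic to $t\mapsto\phi_K^t$ with fixed endpoints. This gives families with all the required properties, except that their supports may leave $Z$ and $K^s\geq-\delta$ may fail. By \eqref{eq:formulas}, both defects disappear after conjugation by $\mu_\eps$ for small $\eps$. The resulting family ends at the conjugate by $\mu_\eps$ of the given data. Continue it with the conjugates of the given data by $\mu_\lambda$, for $\lambda$ increasing from $\eps$ to $1$. The corresponding Hamiltonians $\lambda K\circ\mu_\lambda^{-1}$ are $\geq-\delta$.

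(2) View $\Sigma_0$ as a disc with four bands attached, the boundary point $t=0$ lying on the disc. Take the zero connection on the disc. On each band, take a connection pulled back from its core, whose parallel transport follows one of the four paths, or its inverse, up to time $s$. This connection is flat and vanishes for $s=0$. For a suitable assignment of the paths to the bands, its holonomy along the boundary is $\phi_{K^s}$.

On a collar $[-1,0]\times\R/\Z$ of the boundary, parallel transport from $(0,0)$ gives maps $\Gamma^s(r,t)$, $t\in\R$, with $\Gamma^s(r,t+1)=\Gamma^s(r,t)\phi_{K^s}$. Extend $K^s$ periodically in $t$. Then $h^s(r,t)=\phi^t_{K^s}\Gamma^s(r,t)^{-1}$ is 1--periodic in $t$, and $h^0=\id$. Let $\lambda(r)\in[0,1]$ be $0$ near $-1$ and $1$ near $0$. On the collar, replace the connection by the one defined by $h^{\lambda(r)s}\,\Gamma^s$. It is unchanged near $r=-1$ and equals $-K^s\,dt$ near $r=0$.
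\end{proof}

\subsection{Absorption}

A large compact piece of the affine curve $w^2=z^5-1$ is a symplectic surface in $\C^2$ of genus two with one boundary circle. Its normal bundle is trivial. By the symplectic neighborhood theorem and a dilation, we obtain a symplectic embedding $\iota_0\colon S\times D(2)\to\C^2$ with bounded image, where $S$ is the interior of such a surface. Fix a spine $\Theta_0$ of $S$ and let
\[
W_0=\iota_0(\Theta_0\times\overline{D(1)}).
\]

\begin{prop}\label{prop:absorb}
For each wall $W$ there is an integer $k=k(W)\geq2$ with the following property. Let $n\geq3$ and $0<c<1/k$, and put
\[
m=\lfloor (n-1)/2\rfloor,\qquad N=m\,k^{n-3}.
\]
Then there exists $R>0$ such that, for every neighborhood $U$ of $\hW_0$, there are $g_1,\dots,g_N\in\Ham(B(R))$ for which the sets $g_l(\mu_c\hW)$ are pairwise disjoint and contained in $U$.
\end{prop}

\begin{proof}
Let $\rho$ be given by Proposition \ref{prop:spike}, and fix a closed disc $E\subset S\setminus\Theta_0$. Choose $k>\rho$ such that $1/k$ is smaller than the area of $E$. This choice does not involve $n$.

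Put $Y=D(1)^{n-1}$, and view $S\times Y$ as a bounded subset of $\C^n$ by means of $\iota_0\times\id$. Single out $m$ disjoint pairs of factors $Z_1,\dots,Z_m\cong D(1)^2$ of $Y$, with coordinates $y_1,\dots,y_m$. Each $Z_i$ contains $\overline{B^4(c\rho)}$, and this ball contains $\mu_cW$.

\medskip
\noindent\emph{Step 1: The initial positions.} Fix an area-preserving embedding of $\overline{D(c)}$ onto a disc $E_0\subset E$, and $k$ such embeddings with disjoint images in $D(1)$. Products of the latter images give $k^{n-3}$ disjoint polydiscs $P_\nu\subset D(1)^{n-3}$. For $1\leq i\leq m$ set
\[
A_{i,\nu}=E_0\times\mu_cW\times P_\nu\subset S\times Z_i\times D(1)^{n-3}=S\times Y .
\]
This set is the image of $\mu_c\hW$ under a symplectic embedding of the convex set $\overline{B^4(c\rho)}\times\overline{D(c)}^{\,n-2}$. By the extension after restriction principle \cite{Sch}, the embedding extends to an element of $\Ham(\C^n)$. Choose $R$ so that $B(R)$ contains $S\times Y$ and these $N$ maps belong to $\Ham(B(R))$. None of this depends on $U$. It remains to move the sets $A_{i,\nu}$ to disjoint positions in $U$ by elements of $\Ham(S\times Y)$.

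\medskip
\noindent\emph{Step 2: Deforming the symplectic form.} Let $\Sigma$ be a compact regular neighborhood of $\Theta_0$, disjoint from $E$, with $\Sigma\times Y\subset U$. Write it as the union of a smaller copy $\Sigma_0$ and a collar $[0,1]\times\R/\Z$. We choose the coordinates $(r,t)$ on the collar so that $\partial\Sigma=\{r=1\}$ and $dr\wedge dt>0$. Let $\beta(r)$ decrease from $1$ near $r=0$ to $0$ near $r=1$. Denote the area form of $S$ by $\sigma$, and choose $\delta>0$ such that
\begin{equation}\label{eq:delta}
\sigma>2m\delta\,|\beta'|\,dr\wedge dt\quad\text{on the collar.}
\end{equation}

Proposition \ref{prop:spike}, rescaled by $\mu_c$, gives $K\geq-\delta$ supported in $B^4(c\rho)$ and equal to $2c$ on a neighborhood $V$ of $\mu_cW$. Apply Lemma \ref{lem:flat}(1) to obtain $K^s$. Let $I_i=(\frac{i-1}m,\frac im)$. Choose $\kappa_i\colon[0,1]\to[0,1]$ increasing from $0$ to $1$, with $\kappa_i'$ supported in $I_i$ and $\kappa_i'\leq2m$. Put
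\[
K_i^s(t,y_i)=\kappa_i'(t)\,K^s(\kappa_i(t),y_i).
\]
Let $\alpha_i^s$ be the connection on $S\times Z_i$ which is given by Lemma \ref{lem:flat}(2) for $K_i^s$ over $\Sigma_0$, equals $-\beta(r)K_i^s\,dt$ over the collar, and vanishes elsewhere. On $S\times Y$ define
\[
\alpha^s=\sum_{i=1}^m\alpha_i^s,\qquad \omega_s=\sigma+\omega_Y+d\alpha^s .
\]
Functions of different variables $y_i$ Poisson commute, so the curvature of $\alpha^s$ is the sum of those of the $\alpha_i^s$. It vanishes outside the collar. On the collar it equals $|\beta'|\sum_iK_i^s\,dr\wedge dt$. Since the intervals $I_i$ are disjoint, $\sum_iK_i^s\geq-2m\delta$. By \eqref{eq:delta}, every $\omega_s$ is symplectic.

Consider Moser's vector field, defined by $\omega_s(X_s,\cdot)=-\partial_s\alpha^s$. It vanishes outside a compact subset of the interior of $\Sigma$, times $Y$. Where $y_i\notin B^4(c\rho)$, the factor $Z_i$ splits off from $\omega_s$ and does not appear in $\partial_s\alpha^s$, so $X_s$ has no component along $Z_i$. For the same reason it has no component along the unpaired factor of $Y$, if there is one. Its flow is therefore complete. We obtain a symplectomorphism
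\[
\Psi\colon(S\times Y,\omega_1)\to(S\times Y,\omega_0)
\]
which preserves $\Sigma\times Y$ and is the identity outside this set.

\medskip
\noindent\emph{Step 3: Sliding into the collar.} Let
\[
S_i=(S\setminus\Sigma)\cup\big((0,1]\times I_i\big),\qquad Y_i=\{y\in Y\,|\,y_i\in V\}.
\]
The set $S_i$ is open and connected. On $S_i\times Y_i$, the form $\alpha^1$ equals $-2c\,\beta(r)\kappa_i'(t)\,dt$ over the collar and vanishes elsewhere. So $\omega_1$ restricts to a product form $\sigma_i+\omega_Y$, and the rectangle $(0,1)\times I_i$ has $\sigma_i$--area greater than $2c$.

Hence a compactly supported Hamiltonian isotopy of $(S_i,\sigma_i)$ carries $E_0$ onto a disc $E_i\subset(0,1)\times I_i$. Multiply its Hamiltonian by a function compactly supported in $Y_i$ and equal to $1$ near all the sets $\mu_cW\times P_\nu$. This gives $h_i\in\Ham(S\times Y,\omega_1)$ with
\[
h_i(A_{i,\nu})=E_i\times\mu_cW\times P_\nu .
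\]
These $N$ sets are pairwise disjoint and lie in $\Sigma\times Y$. Since $\Psi$ fixes $A_{i,\nu}$, the maps $\Psi h_i\Psi^{-1}\in\Ham(S\times Y,\omega_0)$ complete the proof.
\end{proof}

\subsection{Hamiltonians supported near a wall}

Let $k_0=k(W_0)$ and set
\[
n_0=2k_0^3+3 .
\]
From now on $n\geq n_0$. The integer $N$ of Proposition \ref{prop:absorb} for $W=W_0$ then satisfies $N>k_0^n$. Fix $c<1/k_0$ so close to $1/k_0$ that $\Lambda=1/c$ satisfies $N>\Lambda^n$. Then
\begin{equation}\label{eq:theta}
\theta:=\frac{\log\Lambda}{\log(N\Lambda)}<\frac1{n+1}.
\end{equation}
Averaging over disjoint balls would give the following estimate with the exponent $1/(n+1)$. The strict inequality in \eqref{eq:theta} is what we need.

\begin{prop}\label{prop:hofer}
For each wall $W$ there is a constant $C$ with the following property. For every $T\geq1$ there is a neighborhood $V$ of $\hW$ such that every family of Hamiltonians $H$ supported in $V$, with $|H|\leq T$, satisfies
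\[
\|\phi_H\|_{CT^\theta}\leq CT^\theta .
\]
\end{prop}

\begin{proof}
Let $R$ be given by Proposition \ref{prop:absorb} for $W_0$ and $c$. We enlarge it so that $\hW_0\subset B(R)$. Put $C_1=\Lambda NC_0R/(\Lambda-1)$. We first construct neighborhoods $V_j$ of $\hW_0$ such that every family $H$ supported in $V_j$ satisfies
\begin{equation}\label{eq:induction}
\|\phi_H\|_{C_0R\Lambda^j}\leq C_1(\Lambda^j-1)+N^{-j}\max|H| .
\end{equation}
For $j=0$ take $V_0=B(R)$. Given $V_j$, Proposition \ref{prop:absorb} provides $g_1,\dots,g_N\in\Ham(B(R))$ and a compact neighborhood $A\subset B(R)$ of $\mu_c\hW_0$ such that the sets $g_l(A)$ are disjoint and lie in $V_j$. Let $H$ be supported in $A$. Applying \eqref{eq:induction} to its average, and using \eqref{eq:average} and \eqref{eq:avcost}, we get
\[
\|\phi_H\|_{C_0R\Lambda^j}\leq NC_0R+C_1(\Lambda^j-1)+N^{-j-1}\max|H| .
\]
Conjugation by $\mu_\Lambda$ multiplies norms, capacities and Hamiltonians by $\Lambda$. By the choice of $C_1$, this gives \eqref{eq:induction} for $j+1$ with $V_{j+1}=\mu_\Lambda(A)$.

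Now let $W$ be any wall and fix $c'<1/k(W)$. By Proposition \ref{prop:absorb}, a neighborhood of $\mu_{c'}\hW$ is sent into $V_j$ by an element of $\Ham(B(R'))$, where $R'$ does not depend on $j$. Conjugating and rescaling, we find $C'$ independent of $j$ such that
\[
\|\phi_H\|_{C'\Lambda^j}\leq C'\Lambda^j+N^{-j}\max|H|
\]
for all $H$ supported in some neighborhood of $\hW$. Take the least $j$ with $(N\Lambda)^j\geq T$. Then $N^{-j}T\leq\Lambda^j\leq\Lambda T^\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:concentration}}

Let $\Pi=[0,\frac13]^2\subset D(1)$, and let $\Theta$ be the 1--skeleton of its subdivision into four equal squares. Then $W=\Theta\times\overline{D(1)}$ is a wall. Put $T_j=4^{(n+1)j}$. Let $\Theta_\eta$ denote the set of points of $\Pi$ within distance $\eta$ of $\Theta$. Choose a decreasing sequence $\eta_j\to0$ such that $\Theta_{\eta_j}\times\Pi^{n-1}$ lies in the neighborhood given by Proposition \ref{prop:hofer} for $T_j$.

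Let $f_j\colon\C\to[0,1]$ be smooth, supported in the interior of $\Pi$, and equal to $1$ at the points of $\Pi$ at distance at least $\eta_j/2$ from $\partial\Pi$. Define
\[
F_j(z)=\prod_{i=1}^nf_j(z_i),\qquad G_j(z)=4^{nj}F_j(2^jz).
\]
The bounds on $G_j$ and the limit of its integral in (1) are clear. Conjugation by $\mu_{4^j}$ turns the families $vG_j$ and $vG_{j+1}$ into
\[
vT_jF_j(z)\qquad\text{and}\qquad vT_j4^nF_{j+1}(2z).
\]
We compare the time--1 maps of these two families. Below, $C$ denotes constants independent of $j$.

Let $\tilde f(z)=\sum_wf_{j+1}(2(z-w))$, where $w$ ranges over $\{0,\frac16\}^2$. For $0\leq l\leq n$ put
\[
P_l(z)=\prod_{i\leq l}\tilde f(z_i)\prod_{i>l}f_j(z_i).
\]
Then $P_0=F_j$. Moreover $vT_jP_n$ is the average of $vT_j4^nF_{j+1}(2z)$ over $4^n$ fixed translations, which we cut off outside a fixed ball. By \eqref{eq:avcost}, the time--1 maps of these last two families differ by an element of norm $\|\cdot\|_C\leq C$.

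The functions $f_j$ and $\tilde f$ are both equal to $1$ on $\Pi\setminus\Theta_{\eta_j}$. So $P_l-P_{l-1}$ is supported in
\[
A_l=\{z\in\Pi^n\,|\,z_l\in\Theta_{\eta_j}\}.
\]
The flow of $P_{l-1}$ preserves $\Pi^n$, and it does not change $z_l$ when $z_l\notin\Theta_{\eta_j}$. Hence it preserves $A_l$. By \eqref{eq:formulas}, the family $\phi_{vT_jP_{l-1}}^{-1}\phi_{vT_jP_l}$ is generated by Hamiltonians supported in $A_l$ and bounded by $T_j$. After a permutation of the coordinates, Proposition \ref{prop:hofer} applies to it.

Summing over $l$ and scaling back, we obtain
\[
\|\phi_{vG_{j+1}}\phi_{vG_j}^{-1}\|_{\rho_j}<\rho_j,\qquad \rho_j=C\,4^{-j}T_j^\theta=C\,4^{-j(1-(n+1)\theta)} .
\]
By \eqref{eq:theta}, $\rho_j$ decreases geometrically to $0$. For $C$ large we also have $Q(2^{-j})\subset B(\rho_j)$. \qed

\section{Stabilization by a torus}\label{sec:stab}

In this section we work on $\C^n\times\T^2$, with coordinates $z$ and $y=(q,p)$. Paths, and their length, size and support, are as in Section \ref{sec:averaging}. Our goal is the following statement.

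\begin{prop}\label{prop:loops}
Let $n\geq n_0$ and let $B\subset\C^n$ be a ball centered at the origin. There are smooth Hamiltonians $K^J$, supported in a fixed compact subset of $(0,1)\times B\times\T^2$, with the following properties.
\begin{enumerate}
\item Each $K^J$ generates a loop. The functions $K^J$ converge uniformly to a function $K$, and the loops converge uniformly to a loop of homeomorphisms $\Phi_t$.
\item On $\{|p|\leq1/8\}$ we have $K_t(z,y)=H_t(z)$ and $\Phi_t(z,y)=(\psi_t(z),y)$, for some $H$ and $\psi_t$.
\item There is $t_\infty\in(0,1)$ such that $H$ is smooth with flow $\psi_t$ for $t<t_\infty$, while $H_t=0$ and $\psi_t=\id$ for $t\geq t_\infty$. The supports of $H_t$ and $\psi_t$ shrink to the origin as $t\to t_\infty$. Moreover $H_t=0$ for $t$ near each term of a sequence $t_J\nearrow t_\infty$.
\item $\int_0^1\int H_t\,dz\,dt=9^{-n}$.
\end{enumerate}
\end{prop}

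\subsection{Hamiltonians with a parameter}

Let $u\colon\T^2\to[-1,1]$ be smooth. To a family $H^v$ on $\C^n$ we associate the Hamiltonian $H^u(t,z,y)=H^{u(y)}(t,z)$.

\begin{lemma}\label{lem:parameter}
The flow of $H^u$ moves $y$ along the orbits of $X_u$. On $\{u=v\}$ it acts on $z$ by $\phi^t_{H^v}$. Its time--1 map depends only on $u$ and on the family $(\phi_{H^v})_v$.
\end{lemma}

\begin{proof}
Hamilton's equations give the first two assertions, and the formula
\[
\phi_{H^u}(z,y)=\big(\phi_{H^v}(z),\,\phi_u^{b(z,v)}(y)\big),\qquad b(z,v)=\int_0^1\partial_vH^v_t(\phi^t_{H^v}(z))\,dt,
\]
where $v=u(y)$. By the flatness of the connection associated with $(v,t)\mapsto\phi_{H^v}^t$, the function $b(\cdot,v)\circ\phi_{H^v}^{-1}$ is the compactly supported Hamiltonian of the vector field $\partial_v\phi_{H^v}\circ\phi_{H^v}^{-1}$. So $b$ is determined by the time--1 maps.
\end{proof}

In particular, the families of Theorem \ref{theo:concentration} satisfy
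\begin{equation}\label{eq:source}
\phi_{H_j^u}\,\phi_{uG_j}=\phi_{uG_{j+1}} ,
\end{equation}
where $uG_j$ denotes the function $u(y)G_j(z)$.

\subsection{Hamiltonians supported near a graph}\label{sec:graph}

The Hamiltonians in the next lemma are very large. The lemma holds because many copies of a graph in $\T^2$ can be separated using only two layers in the $z$ direction.

\begin{lemma}\label{lem:graph}
Let $\Gamma\subset\T^2$ be a finite union of segments, $O$ an open neighborhood of $\Gamma$, and $\delta>0$. There are a neighborhood $V$ of $\Gamma$ and $\ell_*>0$ with the following property. Suppose that $\ell\leq\ell_*$ and that $H$ is supported in $Q(\ell)\times V$, with
\[
|H|\leq2\ell^{-2n}\qquad\text{and}\qquad\Delta(H)\leq\delta .
\]
Then $\phi_H$ is joined to the identity by a path of size at most $4\delta$ and length at most $\delta$, supported in $\{|z|<\delta\}\times O$.
\end{lemma}

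\begin{proof}
The constants implicit in $O(\cdot)$ depend only on $n$, unless a subscript indicates otherwise. Let $\eps>0$ be small compared with $\delta$. Choose an integer $N$ such that $2\cdot4^{2n}\eps^{-2n}/N\leq\eps$.

\medskip
\noindent\emph{Step 1: Separating $N$ copies.} By transversality, there are $h_1,\dots,h_N\in\Ham(O)$ such that the graphs $h_k(\Gamma)$ meet pairwise in finite sets and have no triple points. We may assume that their generating Hamiltonians have $C^1$--norm at most $\eps/N$. Around the crossing points choose disjoint small discs in $O$. Choose functions $\chi_k\in C_c^\infty(O,[0,1])$ as follows: on the disc around a crossing of $h_k(\Gamma)$ and $h_l(\Gamma)$ with $k<l$, we require $\chi_k=0$ and $\chi_l=1$.

Take a compact neighborhood $V\subset O$ of $\Gamma$ and $d>0$ so small that the following holds. Whenever a point of $h_k(V)$ and a point of $h_l(V)$, $k\neq l$, are within distance $d$ of each other, both lie in the disc around one crossing of $h_k(\Gamma)$ and $h_l(\Gamma)$.

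Let $w=(3\ell,0,\dots,0)$, and let $P$ be the linear function on $\C^n$ with $X_P=w$. Then $|P|\leq3\ell^2$ on $Q(\ell)$. The flow of $\chi_k(y)P(z)$ is
\[
(z,y)\longmapsto\big(z+s\chi_k(y)w,\ \phi_{\chi_k}^{sP(z)}(y)\big).
\]
Let $g_k$ be $\id\times h_k$ followed by the time--1 map of this flow. On $Q(\ell)\times\T^2$, the second map moves $y$ by $O_{\chi}(\ell^2)$, which is less than $d/2$ if $\ell_*$ is small.

We claim that the sets $g_k(Q(\ell)\times V)$ are pairwise disjoint. A common point for $k<l$ would come from points of $h_k(V)$ and $h_l(V)$ in the same crossing disc. Its $z$--coordinate would then lie in both $Q(\ell)$ and $Q(\ell)+w$, which is impossible.

Let $H'$ be the average of $H$ over the $g_k$. It is supported in $Q(4\ell)\times O$. If $\ell_*$ is small enough, Lemma \ref{lem:C0average} joins $\phi_H$ to $\phi_{H'}$ by a path of length $O(\eps)$ and size at most $3\delta+O(\eps)$, and $\Delta(H')\leq\delta+O(\eps)$. With $L=4\ell$, we have
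\begin{equation}\label{eq:spread}
\supp H'\subset Q(L)\times O,\qquad |H'|\leq\frac{2\cdot4^{2n}}{N}L^{-2n}.
\end{equation}

\medskip
\noindent\emph{Step 2: Spreading in the $z$ direction.} Average a Hamiltonian satisfying \eqref{eq:spread} over the $2^{2n}$ translations by $(\pm L,\dots,\pm L)$. The result satisfies \eqref{eq:spread} with $2L$ in place of $L$. These translations are isometries, so $\Delta$ does not increase. They move points by $O(L)$, and their linear Hamiltonians have oscillation $O(L^2)$ on the cubes involved.

We may assume $4\ell_*\leq\eps$. Repeat the operation until $\eps\leq L<2\eps$. By Lemma \ref{lem:C0average}, the resulting path has total length $O(\eps^2)$ and size at most $3\delta+O(\eps)$. By the choice of $N$, the final Hamiltonian is bounded by $\eps$. We reach the identity by following its flow backwards.

All the paths are supported in $Q(2\eps)\times O$. The lemma follows if $\eps$ is small enough.
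\end{proof}

\subsection{Proof of Proposition \ref{prop:loops}}

For $J\geq2$ let $\Gamma_J$ be the grid of mesh $2^{-J}$ in $\T^2$, and put $\delta_J=2^{1-J}$. Let
\[
\T_+=\{|p|\leq\tfrac14\},\qquad \T_-=\{\tfrac14\leq p\leq\tfrac34\},\qquad O_-=\{\tfrac18<p<\tfrac78\}.
\]
We apply Lemma \ref{lem:graph} to two triples:
\[
(\Gamma_J,\ \T^2,\ \delta_J)\qquad\text{and}\qquad(\Gamma_{J+1}\cap\T_-,\ O_-,\ \delta_J).
\]
Call the resulting neighborhoods $V_J$ and $V_J'$.

Choose a bump function with values in $[0,1]$, compactly supported in one open square of $\Gamma_J$. Let $\chi_J$ be the sum of its translates over all the squares, and let $\chi_J^\pm$ be the partial sums over the squares in $\T_\pm$. By taking the bump equal to $1$ outside a thin neighborhood of the boundary of its square, we arrange that
\[
\overline{\{\chi_J\neq1\}}\subset V_J,\qquad E_J\cup E_{J+1}\subset V_J',\quad\text{where }E_J=\overline{\{\chi_J\neq1\}}\cap\T_- .
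\]
These are finitely many conditions on each $\chi_J$. Set
\[
u_J=1-2\chi_J^- .
\]
This function takes values in $[-1,1]$ and equals $1$ on $\T_+$. Its flow preserves every square of $\Gamma_J$.

Choose an increasing sequence of integers $j_J$ so large that the following conditions hold, with $\ell_J=2^{-j_J}$.
\begin{itemize}
\item $\ell_J$ is smaller than the constants $\ell_*$ of both triples, for the indices $J$ and $J-1$.
\item The product of $Q(\ell_J)$ with a square of $\Gamma_J$ has diameter at most $\delta_J$.
\item $\sum_{j\geq j_J}\rho_j\leq\delta_J$, and $B(\rho_{j_J})\subset\{|z|<\delta_J\}$.
\end{itemize}
Write $G^J=G_{j_J}$ and $g_J=\phi_{u_JG^J}$. Call a path \emph{$J$--small} if its size and length are $O(\delta_J)$ and it is supported in $\{|z|<\delta_J\}\times\T^2$.

\begin{claim*}
There is a $J$--small path from $g_J$ to $g_{J+1}$ whose Hamiltonian does not depend on $y$ on $\{|p|\leq1/8\}$.
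\end{claim*}

\begin{proof}
First follow the flows of $H_j^{u_J}$ for $j_J\leq j<j_{J+1}$. By \eqref{eq:source}, this leads from $g_J$ to $\phi_{u_JG}$, where $G=G^{J+1}$. By Lemma \ref{lem:parameter}, the maps along this path preserve the product of $B(\rho_{j_J})$ with each square of $\Gamma_J$, and they are the identity outside these sets. So the path is $J$--small. Since $u_J=1$ on $\T_+$, its Hamiltonian is independent of $y$ there.

Next, $\phi_{u_JG}^{-1}\phi_{u_{J+1}G}$ is generated by
\[
F_t=\big((u_{J+1}-u_J)G\big)\circ\phi^t_{u_JG}.
\]
The function $u_{J+1}-u_J$ is supported in $E_J\cup E_{J+1}$, and the flow of $u_JG$ does not change $y$ when $y\notin E_J$. Hence $F$ is supported in $Q(\ell_{J+1})\times V_J'$. It is bounded by $2\ell_{J+1}^{-2n}$. Its flow preserves the product of $Q(\ell_{J+1})$ with each square of $\Gamma_J$, so $\Delta(F)\leq\delta_J$.

Lemma \ref{lem:graph} now gives a $J$--small path $c_s$ from the identity to $\phi_F$, supported over $O_-$. The path $\phi_{u_JG}\,c_s$ ends at $g_{J+1}$. It is $J$--small, and its Hamiltonian vanishes on $\{|p|\leq1/8\}$.
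\end{proof}

\begin{claim*}
There is a $J$--small path from $g_J$ to the identity.
\end{claim*}

\begin{proof}
Write $G=G^J$. We have $u_J=(1-\chi_J)+\chi_J^+-\chi_J^-$, and the three terms Poisson commute. Let $\tau_s$ be the translation $p\mapsto p+s/2$, and put $a=\phi_{\chi_J^+G}$. Since $\chi_J^-=\chi_J^+\circ\tau_1^{-1}$, we get
\[
g_J=\phi_{(1-\chi_J)G}\cdot a\cdot\tau_1a^{-1}\tau_1^{-1}.
\]
The path $c_s=\tau_sa^{-1}\tau_s^{-1}$ preserves the translated squares. It is generated by $\pm\frac12(q-q\circ c_s^{-1})$, where the difference is computed within each square. This function is bounded by $2^{-J}$ and is supported in $Q(\ell_J)\times\T^2$. Thus $a\,c_s$ is a $J$--small path from the identity to $a\,\tau_1a^{-1}\tau_1^{-1}$. The remaining factor $\phi_{(1-\chi_J)G}$ is joined to the identity by Lemma \ref{lem:graph}, applied to the triple $(\Gamma_J,\T^2,\delta_J)$.
\end{proof}

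We now assemble these paths. Choose $J_0$ with $\{|z|\leq\delta_{J_0}\}\subset B$, and times
\[
0<t_{J_0}<t_{J_0+1}<\cdots\nearrow t_\infty<1
\]
with $t_{J+1}-t_J$ proportional to $2^{-J/2}$. Define $\Phi_t$ as follows. On $[0,t_{J_0}]$, follow the flow of $u_{J_0}G^{J_0}$ from the identity to $g_{J_0}$. On $[t_J,t_{J+1}]$, follow the path of the first claim. For $t\geq t_\infty$, put $\Phi_t=\id$.

We parametrize all the pieces so that their Hamiltonians vanish near the endpoints. Since the lengths are $O(2^{-J})$, we can also arrange that the Hamiltonian $K$ is $O(2^{-J/2})$ on $[t_J,t_{J+1}]$. Setting $K_t=0$ for $t\geq t_\infty$, we see that $K$ and $\Phi$ are continuous.

Let $K^J$ agree with $K$ on $[0,t_J]$. On $[t_J,t_{J+1}]$ let it generate the path of the second claim, parametrized in the same manner, and let it vanish afterwards. It generates a smooth loop, and (1) holds. Properties (2) and (3) follow from the first claim. Finally, $\psi_{t_J}=\phi_{G^J}$. The Calabi invariant depends only on the time--1 map, so
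\[
\int_0^{t_J}\!\!\int H_t\,dz\,dt=\int G^J\longrightarrow9^{-n}.
\]
This proves (4). \qed

\section{Proof of the main theorem (Theorem \ref{theo:main})}\label{sec:proof}

Choose an embedded circle $\gamma\subset M$ and a closed 1--form $\xi$ with $\int_\gamma\xi=1$. The circle is isotropic and its symplectic normal bundle is trivial. So it has a tubular neighborhood of the form
\[
\mathcal T=B\times(0,1)\times\R/\tau\Z,\qquad \omega=\omega_{\C^n}+dt\wedge ds,
\]
for some ball $B\subset\C^n$ and some $\tau>0$. Here $\gamma$ is isotopic to an $s$--circle. Apply Proposition \ref{prop:loops} to $B$, and replace $\gamma$ by the circle $\{z=0,\ t=t_\infty\}$.

If $F$ is a smooth Hamiltonian, its \emph{suspension}
\[
(x,t,s)\longmapsto\big(\phi_F^t(x),\ t,\ s+F_t(\phi_F^t(x))\big)
\]
is a symplectic diffeomorphism. By analogy, we define
\begin{align*}
\psi(z,t,s)&=\big(\psi_t(z),\ t,\ s+H_t(\psi_t(z))\big)&&\text{on }\mathcal T,\\
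\phi(z,y,t,s)&=\big(\Phi_t(z,y),\ t,\ s+K_t(\Phi_t(z,y))\big)&&\text{on }\mathcal T\times\T^2 .
\end{align*}
Both maps are compactly supported homeomorphisms. We extend them by the identity to $M$ and $M\times\T^2$. The proof is divided into three claims.

\begin{claim*}
The map $\phi$ is a symplectic homeomorphism, and assertions (1) and (2) of Theorem \ref{theo:main} hold.
\end{claim*}

\begin{proof}
Since $K^J$ generates a loop, its suspension is compactly supported in $\mathcal T\times\T^2$. It therefore extends to a symplectomorphism of $M\times\T^2$. By Proposition \ref{prop:loops}(1), these maps converge uniformly to $\phi$. Assertion (1) is Proposition \ref{prop:loops}(2).

By Proposition \ref{prop:loops}(3), $\psi$ fixes $\gamma$ and is a symplectic diffeomorphism of its complement. In particular it preserves the volume. Let $H^J$ be equal to $H$ for $t\leq t_J$ and to $0$ for $t\geq t_J$. This is a smooth Hamiltonian. Its suspension is a symplectomorphism of $\mathcal T$, although it is not compactly supported. As $J\to\infty$, these maps converge uniformly to $\psi|_{\mathcal T}$, and their inverses converge to its inverse. So $\psi$ is locally symplectic.
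\end{proof}

It remains to prove (3). Suppose, for a contradiction, that symplectomorphisms $f_k$ of $M$ converge uniformly to $\psi$. Join the identity to $\psi$ by the straight-line homotopy in $\mathcal T$, along which $s$ changes by $H_t(\psi_t(z))$. Continue from $\psi$ to $f_k$ along short geodesics. After a small smoothing with fixed endpoints, we obtain smooth homotopies
\[
h_k\colon[0,1]\times M\to M
\]
from the identity to $f_k$. Denote by $\lambda$ the variable in $[0,1]$, and define a function and a 1--form on $M$ by
\[
A_k=\int_0^1\iota_{\partial_\lambda}h_k^*\xi\,d\lambda,\qquad \vartheta_k=\int_0^1\iota_{\partial_\lambda}h_k^*\omega\,d\lambda .
\]
We have $d\vartheta_k=f_k^*\omega-\omega=0$. The class of $\vartheta_k$ is the flux of the homotopy, and the integral of $A_k$ is its mass flow evaluated on $\xi$.

The next claim is the classical relation between these two quantities. We include its proof because $h_k$ is not an isotopy.

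\begin{claim*}
For every $k$,
\begin{equation}\label{eq:massflux}
\int_MA_k\,\omega^{n+1}=(n+1)\int_M\xi\wedge\vartheta_k\wedge\omega^n .
\end{equation}
\end{claim*}

\begin{proof}
Integrating up to $\lambda$ instead of $1$, we obtain a function $A$ and a 1--form $\vartheta$ on $[0,1]\times M$. They vanish for $\lambda=0$, equal $A_k$ and $\vartheta_k$ for $\lambda=1$, and satisfy
\[
h_k^*\xi=\xi+dA,\qquad h_k^*\omega=\omega+d\vartheta .
\]
For degree reasons $\xi\wedge\omega^{n+1}=0$ on $M$. Pulling this back, we get
\[
0=d\big(A\,(h_k^*\omega)^{n+1}\big)-d\Big(\xi\wedge\vartheta\wedge\sum_{i=0}^n\omega^i\wedge(h_k^*\omega)^{n-i}\Big).
\]
Now apply Stokes' theorem on $[0,1]\times M$ and use $f_k^*\omega=\omega$.
\end{proof}

\begin{claim*}
The classes $[\vartheta_k]$ converge to $0$ in $H^1(M;\R)$.
\end{claim*}

\begin{proof}
The support of $\psi$ lies in a closed tubular neighborhood $\mathcal T'\subset\mathcal T$ of $\gamma$, of product form. By general position, $H_1(M;\R)$ is spanned by embedded circles disjoint from $\mathcal T'$. Let $\gamma'$ be one of them. A thin tubular neighborhood of $\gamma'$ contains a Lagrangian torus $L=S^1\times\T^n$, disjoint from $\mathcal T'$, whose first factor is homotopic to $\gamma'$.

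Fix $\eps>0$ small, and identify a neighborhood of $L$ with $L\times\{|\eta|<\eps\}\subset T^*L$. Near $L$, the homotopy from the identity to $\psi$ is constant. Hence $h_k([0,1]\times L)$ lies in this neighborhood for large $k$. By Stokes' theorem, $[\vartheta_k|_L]$ is, up to sign, the Liouville class $\eta_k\in\R^{n+1}$ of the Lagrangian embedding $f_k|_L$.

We now use the argument of Benci and Sikorav \cite{Sik89}. The embedding $f_k|_L$ is homotopic to the zero section, so its translate by $-\eta_k$ in the fibers is exact. By Gromov's theorem \cite{Gro}, a closed exact Lagrangian submanifold of $T^*L$ meets the zero section. Therefore $|\eta_k|<\eps$. Since $\eps$ is arbitrary, $\int_{\gamma'}\vartheta_k\to0$.
\end{proof}

\noindent\textbf{End of the proof of Theorem \ref{theo:main}.}
By the last claim, the right-hand side of \eqref{eq:massflux} tends to $0$. Let us compute the limit of the left-hand side.

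The value $A_k(x)$ is the integral of $\xi$ along the track of $x$. On $\mathcal T$ we can write $\xi=\tau^{-1}ds+dF$ for a function $F$. So $A_k$ converges uniformly to the function which vanishes outside $\mathcal T$ and is equal on $\mathcal T$ to
\[
\tau^{-1}H_t(\psi_t(z))+F\circ\psi-F .
\]
Since $\psi$ preserves the volume and is compactly supported in $\mathcal T$, the term $F\circ\psi-F$ has integral zero. By Proposition \ref{prop:loops}(4),
\[
\int_MA_k\,\omega^{n+1}\longrightarrow(n+1)!\int_0^1\!\!\int H_t\,dz\,dt=(n+1)!\;9^{-n}\neq0 .
\]
This contradicts \eqref{eq:massflux}. Hence $\psi$ is not a symplectic homeomorphism. \qed

\begin{proof}[Proof of Corollary \ref{corol:tori}]
Put $n=k_1-1$ and $M=\T^{2n}\times\T^2$. In the construction above, take for $(t,s)$ the coordinates of the last factor of $M$, so that $\tau=1$. The product of $\phi$ with the identity of $\T^{2k_2-2}$ is a symplectic homeomorphism which preserves $C$. Its reduction is $\psi$, which preserves the volume and is not a symplectic homeomorphism.

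Extend the truncated Hamiltonians $H^J$ periodically in $t$. Their suspensions $\tilde\psi^J$ are symplectomorphisms of the covering space $\widetilde M=\T^{2n}\times\R\times\R/\Z$. For $t\in[0,1]$ and $i\in\Z$ we have
\[
\phi^{t+i}_{H^J}=\phi^t_{H^J}\,(\psi_{t_J})^i .
\]
All the powers of $\psi_{t_J}$ are supported in a ball which shrinks to a point as $J\to\infty$. It follows that $\tilde\psi^J$ converges uniformly on $\widetilde M$ to the lift $\tilde\psi$ of $\psi$. The inverses converge as well.

Let $U\subset M$ be open and simply connected, and let $U'\Subset U$. Lift $U$ homeomorphically to $\widetilde M$, and let $A$ be the corresponding lift of $\overline{U'}$. The compact set $\tilde\psi(A)$ is at positive distance from its non-trivial deck translates. So, for large $J$, the projection of $\tilde\psi^J$ to $M$ embeds $U'$ symplectically onto a relatively compact subset of $\psi(U)$. Hence $\check c(U)\leq\check c(\psi(U))$. The same argument for $\psi^{-1}$ gives equality.

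Finally, apply this embedding statement to symplectically embedded open balls. It shows that $\psi$ and $\psi^{-1}$ do not decrease the Gromov width of any open set.
\end{proof}

\end{document}
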